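\documentclass[11pt]{amsart}
\usepackage[paper=a4paper,text={155mm,230mm},centering]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Quantitative null-bordism]{Quantitative null-bordism with polylogarithmic overhead and stable linearity}
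\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a null-cobordant closed $n$-manifold with bounded local geometry and volume $V$ bounds a manifold with bounded local geometry and volume $O(V\log^n V)$. The best earlier bound was $O(V^{1+\epsilon})$. We also prove Gromov's conjectured linear bound in a stable form: for all large $r$, the union of $r$ copies of the manifold bounds a manifold of volume $O(rV)$. These results hold in the smooth and PL categories, with or without orientations. They extend to null-bordism over the Baumslag--Dyer--Heller acyclic groups, with constants independent of the group. For general acyclic groups, we show that the linear bordism question of Cha and Lim has a negative answer in every dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

Gromov~\cite{Gromov} asked how large a manifold must be in order to fill a given null-cobordant manifold. To measure size, say that a Riemannian metric has \emph{bounded local geometry} if its sectional curvatures lie in $[-1,1]$, its injectivity radius is at least $1$, and it is a product on a unit collar of the boundary. The \emph{complexity} $V(M)$ of a compact smooth manifold is the infimum of the volumes of such metrics. Gromov's linearity conjecture predicts that every null-cobordant closed $n$-manifold $M$ bounds some $W$ with $V(W)\le C(n)\cdot V(M)$. In the PL category we use the following counterparts of volume and bounded geometry.

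\begin{definition}
For a finite simplicial complex $K$, let $\Delta(K)$ be the number of its simplices. We say that $K$ has \emph{type $L$} if no vertex belongs to more than $L$ simplices.
\end{definition}

Chambers, Dotterrer, Manin and Weinberger~\cite{CDMW} found smooth null-cobordisms of complexity $O(V(M)^{1+\epsilon})$ for each $\epsilon>0$. Manin and Weinberger~\cite{MW} obtained the same exponent for PL manifolds of a fixed type. To our knowledge these are the best general bounds to date; see the recent account in~\cite{Lim}.

Linear bounds are known for a related problem. For a manifold $M$ over a group $G$, that is, with a map $M\to BG$, a \emph{bordism to a trivial end} is a bordism over $G$ from $M$ to a manifold whose map is constant. Cha and Lim~\cite{CL} constructed such bordisms with linear complexity over the acyclic groups $\cA(G)\supset G$ of Baumslag, Dyer and Heller~\cite{BDH}. For faithful representations there are other constructions, due to Lim and Weinberger~\cite{LW} and to Lim~\cite{Lim}. All of these leave the trivial end unfilled, and filling it is Gromov's problem again.

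\subsection{Polylogarithmic and stably linear null-cobordism}

Our first result replaces the factor $V^\epsilon$ by a power of $\log V$. Throughout, $n\ge1$. Theorems~\ref{thm:polylog}--\ref{thm:groups} hold in the unoriented and in the oriented category, with ``null-cobordant'' understood in the category under consideration.

\begin{theoremalpha}\label{thm:polylog}
Let $M$ be a closed null-cobordant $n$-manifold.
\begin{enumerate}
\item If $M$ is a triangulated PL manifold of type $L$, then its triangulation extends to a PL null-cobordism $W$ of type $C(n,L)$ with
\[
\Delta(W)\le C(n,L)\cdot\Delta(M)\cdot(\log\Delta(M))^n.
\]
\item If $M$ is smooth, then it has a smooth null-cobordism $W$ with
\[
V(W)\le C(n)\cdot V(M)\cdot\bigl(\log(2+V(M))\bigr)^n.
\]
\end{enumerate}
\end{theoremalpha}

The logarithm disappears if many copies of $M$ are filled at once. Write $rM$ for the disjoint union of $r$ copies of $M$, all with the same orientation in the oriented case.

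\begin{theoremalpha}\label{thm:stable}
Let $M$ be a closed null-cobordant $n$-manifold. The following hold for all sufficiently large $r$, where the threshold depends on $M$.
\begin{enumerate}
\item If $M$ is a triangulated PL manifold of type $L$, then the triangulation of $rM$ extends to a PL null-cobordism $W$ of type $C(n,L)$ with $\Delta(W)\le C(n,L)\cdot r\cdot\Delta(M)$.
\item If $M$ is smooth, then $rM$ has a smooth null-cobordism $W$ with $V(W)\le C(n)\cdot r\cdot V(M)$.
\end{enumerate}
\end{theoremalpha}

The content of Theorem~\ref{thm:stable} is in the oriented case, since unoriented copies can be paired off by cylinders. It shows that no additive invariant can disprove Gromov's conjecture. Indeed, suppose that a real-valued invariant $\iota$ is additive under disjoint union and satisfies $|\iota(\partial W)|\le V(W)$. Then $|\iota(M)|\le C(n)\cdot V(M)$ for every null-cobordant $M$.

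\begin{remark}
We neither prove nor disprove Gromov's conjecture itself, and we do not claim that the exponent $n$ is optimal. The logarithm enters at one place only, Proposition~\ref{prop:cone}, which is a statement about simplicial complexes. The same statement without the logarithm would imply the conjecture.
\end{remark}

\begin{remark}
Our PL results require a bound on the type, as do those of~\cite{MW}. In dimension $3$ this is no restriction: a closed $3$-manifold with $V$ tetrahedra has a triangulation of universally bounded type with $O(V)$ simplices \cite[Section~2.1]{MW}. So it bounds a $4$-manifold with $O(V\log^3V)$ simplices. The earlier bounds were $O(V^2)$, due to Costantino and Thurston~\cite{CT}, and $O(V^{1+\epsilon})$~\cite{MW}.
\end{remark}

\subsection{Null-bordism over acyclic groups}

Together with the main theorem of Cha and Lim, the results above remove the trivial end. This improves the $O(V^{1+\epsilon})$ null-bordisms of \cite[Remarks~1.6 and~1.8]{CL}.

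\begin{theoremalpha}\label{thm:groups}
Let $G$ be any group, and let $M$ be a closed $n$-manifold over $\cA(G)$ whose underlying manifold is null-cobordant. Assume that $M$ is smooth, or PL of type $L$. Then $M$ has a null-bordism over $\cA(G)$ satisfying the bounds of Theorem~\ref{thm:polylog}. For all large $r$, the manifold $rM$ has one satisfying the linear bounds of Theorem~\ref{thm:stable}. The constants depend neither on $G$ nor on the map $M\to B\cA(G)$.
\end{theoremalpha}

In Theorem~\ref{thm:groups} we do not assert that the boundary keeps its given triangulation.

Cha and Lim asked whether linear bordisms to a trivial end exist over every group for which some such bordism exists, and in particular over every acyclic group \cite[Questions~1.2 and~1.3]{CL}. They gave counterexamples for $n=1$ and posed the questions for $n>1$. The answer is negative in all dimensions, even if the constant may depend on the group and the manifold.

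\begin{theoremalpha}\label{thm:counterexample}
For each $n\ge1$ there are an acyclic group $\Gamma$ and maps $\phi_k\colon T^n\to B\Gamma$ of the $n$-torus, $k\ge1$, with the following property. Every triangulated PL bordism over $\Gamma$ from $(T^n,\phi_k)$ to a trivial end, orientable or not, has at least $k/n$ simplices of dimension $n+1$.
\end{theoremalpha}

\subsubsection*{Method of the proof}
The arguments of \cite{CDMW,MW} embed $M$ in a Euclidean ball of large fixed dimension, and this step causes their loss of $V^\epsilon$. We show that any contractible complex $K\supset M$ of bounded type can serve in place of the ball, provided that the fundamental cycle and the Pontryagin cycles of $M$ bound real chains with bounded coefficients in $K$. The proof is an Atiyah--Hirzebruch induction over the skeleta of $K$, in the spirit of~\cite{CL}. It also uses the rounding of real chains from~\cite{CDMW} and the local formulae of Levitt and Rourke~\cite{LR}.

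We obtain $K$ by folding the cone on $M$ into a product of binary trees along random paths. Small cones of bounded degree were constructed earlier by Berdnikov~\cite{Berdnikov}, and we claim no novelty for their existence as such. We need a version in which the fillings are controlled as well, so we give a complete construction. Products of trees play a similar role in range searching~\cite{Bentley} and in thick embeddings of graphs~\cite{BH}.

For Theorem~\ref{thm:stable}, the fillings come from a relative version of Gaifullin's realization of cycles by permutohedra~\cite{Gaifullin2}. For Theorem~\ref{thm:counterexample}, we count branch points in a Bass--Serre tree. This idea is familiar from accessibility arguments and from the bounded cohomology of graphs of groups~\cite{BBFIPP}.

\subsubsection*{Organization of the paper}
Section~\ref{sec:criterion} turns bounded chains into null-cobordisms. Section~\ref{sec:cone} constructs the cones, and Section~\ref{sec:stable} constructs linear fillings of multiples of a cycle. Theorems~\ref{thm:polylog}, \ref{thm:stable} and~\ref{thm:groups} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:acyclic}, which is independent of the others, proves Theorem~\ref{thm:counterexample}.

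\section{Null-cobordism from bounded chains}\label{sec:criterion}

Fix $n$ and $L$. A quantity is \emph{bounded} if it is at most a constant depending only on $n$ and $L$, and $C$ denotes various such constants. We often apply a statement with $L$ replaced by a bounded constant. Complexes are finite, and are simplicial unless we call them cell complexes. Chain complexes are augmented, so the coefficients of a $0$-cycle sum to zero. A real chain $a$ is \emph{bounded} if $\|a\|_\infty$ is bounded.

A simplicial map $f\colon X\to K$ is \emph{tame} if both complexes have bounded type and each vertex of $K$ has boundedly many vertices in its preimage. In that case $\Delta(X)\le C\Delta(K)$, and $f_*$ sends bounded chains to bounded chains.

We triangulate a regular cell complex \emph{by coning} as follows. Keep a specified simplicial subcomplex unchanged, and replace every other cell by the cone on its boundary, in order of increasing dimension. Suppose that each vertex lies in boundedly many cells and each cell has boundedly many faces. Then the result has bounded type, and the number of cells and the norms of chains change by bounded factors.

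\subsection{Manifolds and characteristic cycles}

To treat all cases together, let $B$ be one of $BPL$, $BSPL$, $BO$, $BSO$. In this section a \emph{manifold} is a compact PL manifold with a homotopy class of lifts of its stable tangent bundle along $B\to BPL$. By smoothing theory~\cite{HM}, a lift to $BO$ amounts to a concordance class of smoothings, and concordant smoothings are diffeomorphic. Let $\Omega_*$ be the associated bordism theory. We use three classical facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The fiber of $B\to BPL$ has finite homotopy groups~\cite{HM,KM}. Hence a compact PL manifold carries only finitely many such structures.
\item\label{F2} The groups $\Omega_q$ are finitely generated. They are finite in the unoriented cases. In the oriented cases, rational Pontryagin numbers detect $\Omega_q\otimes\Q$ \cite{Thom,Williamson}.
\item\label{F3} Let $F$ be a monomial in the rational Pontryagin classes, of degree $q\le n$. There is a rational function $\lambda_F$ on isomorphism classes of oriented triangulated PL $(q-1)$-spheres, changing sign with the orientation, with the following property. For each closed oriented triangulated $(n+1)$-manifold $W$, the chain
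\[
c_F(W)=\sum_{\dim\sigma=n+1-q}\lambda_F(\lk\sigma)\,\sigma
\]
is a cycle Poincar\'e dual to $F(W)$ (\cite{LR}; see also \cite[Theorem~2.1]{Gaifullin1}). We include $F=1$, for which $c_F(W)$ is the fundamental cycle.
\end{enumerate}

If $W$ has boundary, define $c_F(W)$ by summing over the simplices not contained in $\partial W$. Applying \ref{F3} to the double shows that this is a relative cycle dual to $F(W)$. So $\partial c_F(W)$ represents $F\cap[\partial W]$. If $W$ has bounded type, only finitely many links can occur. In that case $c_F(W)$ is bounded and has bounded denominators.

For a closed triangulated $n$-manifold $M$, the \emph{standard collar} is $M\times[0,1]$, triangulated by coning with both ends kept. In the oriented case, orient it so that $M\times0$ has the orientation of $M$. Define the \emph{characteristic cycle} $z_F(M)$ to be the part of $\partial c_F(M\times[0,1])$ lying on $M\times 0$.

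If $M$ is null-cobordant, its Pontryagin numbers vanish, so $z_F(M)$ is a cycle in the augmented sense also when $q=n$. The cycle $z_F(rM)$ consists of a copy of $z_F(M)$ on each copy of $M$. Since the formula is local, $z_F(M)$ is the part of $\partial c_F(W)$ on $M$ for every bordism $W$ that begins with the standard collar of $M$. In the unoriented cases, we regard the list of characteristic cycles as empty.

\subsection{Construction of a null-cobordism}

\begin{proposition}\label{prop:criterion}
Let $M$ be a closed null-cobordant triangulated $n$-manifold which is a subcomplex of a contractible complex $K$ of type $L$. Suppose that each characteristic cycle $z_F(M)$ bounds a real chain $a_F$ in $K$ with $\|a_F\|_\infty\le L$. Then the triangulation of $M$ extends to a null-cobordism $W$ of bounded type with $\Delta(W)\le C\Delta(K)$.
\end{proposition}

\begin{proof}
For $p=n,n-1,\ldots,-1$ we construct a triangulated bordism $W_p$ from $M$ to a manifold $M_p$, beginning with the standard collar. We also construct a tame map $f\colon W_p\to K$ which extends the inclusion of $M$ and sends $M_p$ into the skeleton $K^{(p)}$. Then $M_{-1}$ is empty, and $W=W_{-1}$ is as required.

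Let $W_n$ be the standard collar. Map both ends by the inclusion, and send the center of $\tau\times[0,1]$ to a vertex of $\tau$. Now suppose that $W_p$ is given, with $p\ge0$, and put $q=n-p$.

\smallskip\noindent\emph{Step 1: the obstruction cycle.}
The map $f$ induces simplicial maps $f'$ and $f''$ from the first and second barycentric subdivisions of $M_p$ to those of $K^{(p)}$. For a $p$-simplex $\sigma$ of $K$, with barycenter $\hat\sigma$, let $N_\sigma\subset M_p''$ be the derived neighborhood of the full subcomplex $(f')^{-1}(\hat\sigma)$. It is a regular neighborhood, hence a codimension zero submanifold~\cite{RS}. The $N_\sigma$ are disjoint, since $f''(N_\sigma)$ lies in the interior of $\sigma$.

A vertex of $(K^{(p)})''$ is a chain $\tau_0<\cdots<\tau_k$ of simplices. Sending it to a vertex of $\tau_0$ defines a simplicial map $\pi\colon (K^{(p)})''\to K^{(p)}$. A simplex containing none of the vertices $\hat\sigma$ is sent into $K^{(p-1)}$. Thus $g=\pi f''$ maps $(N_\sigma,\partial N_\sigma)$ to $(\sigma,\partial\sigma)$, and it maps the complement of the $N_\sigma$ into $K^{(p-1)}$.

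The map $g$ sends the subdivision of each simplex $\tau$ of $M_p$ into $f(\tau)$. Attach to $W_p$ a cylinder from $M_p$ to $M_p''$, triangulated by coning, and send the center of $\tau\times[0,1]$ to a vertex of $f(\tau)$. In this way we may replace $(M_p,f)$ by $(M_p'',g)$, preserving tameness.

The image of $[M_p]\in\Omega_n(K^{(p)})$ in
\[
\Omega_n(K^{(p)},K^{(p-1)})=\bigoplus_\sigma\Omega_n(\sigma,\partial\sigma)=C_p(K;\Omega_q)
\]
is $o=\sum_\sigma[N_\sigma,g]$. Here $P\in\Omega_q$ is identified with $P\times\sigma$. For $p>0$, exactness shows that $o$ is a cycle. For $p=0$ it is a cycle because $[M_0]=[M]=0$ in $\Omega_n$.

Each $N_\sigma$ has boundedly many simplices. By \ref{F1}, the triangulated manifolds $N_\sigma$, together with their maps to a $p$-simplex, belong up to isomorphism to a finite list depending only on $n$ and $L$. In particular, the coefficients of $o$ lie in a fixed finite subset of $\Omega_q$.

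\smallskip\noindent\emph{Step 2: a bounded filling of the obstruction.}
We claim that $o=\partial b$, where the coefficients of $b\in C_{p+1}(K;\Omega_q)$ also lie in a finite set depending only on $n$ and $L$. Fix a splitting of $\Omega_q$ into a finite group and copies of $\Z$. The component of $o$ in the finite group bounds because $K$ is contractible, and any filling will do.

Let $o'$ be a component in one of the copies of $\Z$. By \ref{F2}, it is a fixed rational linear combination of the cycles $F(o)$ obtained by applying Pontryagin numbers of degree $q$ to the coefficients of $o$. The natural homomorphism
\[
\Omega_n(X,A)\longrightarrow H_p(X,A;\Q),\qquad [N,g]\longmapsto g_*(F\cap[N,\partial N]),
\]
takes $P\times\sigma$ to $F[P]\,\sigma$. Hence $F(o)$ represents $f_*(F\cap[M_p])$ in $H_p(K^{(p)};\Q)$. Homologous $p$-cycles in $K^{(p)}$ are equal, so
\[
\partial f_*c_F(W_p)=z_F(M)-F(o).
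\]
Therefore $F(o)$ is the boundary of the bounded chain $a_F-f_*c_F(W_p)$. It follows that $o'=\partial a$ for a bounded real chain $a$.

Since $K$ is contractible, $o'=\partial b_0$ for an integral chain $b_0$, and $b_0-a=\partial e$ for a real chain $e$. Round the coefficients of $e$ down to obtain $\lfloor e\rfloor$. The chain
\[
b_0-\partial\lfloor e\rfloor=a+\partial(e-\lfloor e\rfloor)
\]
is integral and bounded, and its boundary is $o'$. This proves the claim.

\smallskip\noindent\emph{Step 3: cancelling the obstruction.}
Fix a triangulated representative $P_\beta$ of each $\beta\in\Omega_q$. Let
\[
U=\bigsqcup_{\dim\mu=p+1}P_{b(\mu)}\times\mu,
\]
with the product triangulation and the projection to $K$. This map is tame by Step~2. The boundary $\partial U$ maps into $K^{(p)}$, and its obstruction cycle is $\pm\partial b=\pm o$. Add $U$ to $W_p$ as a disjoint component, with the appropriate sign, and repeat Step~1. We may now assume that $o=0$.

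\smallskip\noindent\emph{Step 4: passing to the lower skeleton.}
Each $[N_\sigma,g]$ now vanishes in $\Omega_n(\sigma,\partial\sigma)$. So there is a manifold $H_\sigma$ whose boundary is the union of $N_\sigma$ and a manifold $N'_\sigma$ along their common boundary, and $g$ extends to a map $N'_\sigma\to\partial\sigma$. By relative simplicial approximation~\cite{Zeeman}, we can make this extension simplicial without changing the triangulation of $\partial N_\sigma$. Extend the triangulation of $\partial H_\sigma$ over $H_\sigma$, and send the interior vertices to any vertex of $\sigma$. By coning the simplices outside $N_\sigma$, we may assume that $N_\sigma$ is a full subcomplex.

Make these choices once for each null-bordant member of the finite list from Step~1. Then the $H_\sigma$ have boundedly many simplices. Attach each $H_\sigma$ to $W_p$ along $N_\sigma$. The resulting bordism $W_{p-1}$ maps tamely to $K$, and its new end maps into $K^{(p-1)}$. There are $n+1$ rounds, so all constants remain bounded.
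\end{proof}

\subsection{Spreading a chain}

An $\ell^1$ bound on a filling can be traded for an $\ell^\infty$ bound by enlarging the complex. Let $\cT$ be the infinite rooted binary tree.

\begin{lemma}\label{lem:spread}
Let $K$ have type $L$, and let $a$ be a real chain in $K$ with $\|\partial a\|_\infty\le L$. Then $K$ is a deformation retract of a complex $K^+$ of bounded type with $\Delta(K^+)\le C(\Delta(K)+\|a\|_1)$, in which $\partial a$ bounds a bounded real chain.
\end{lemma}

\begin{proof}
Put $a_0=a$. For $\ell\ge1$, let $a_\ell$ be the part of $a$ on the simplices with $|a(\sigma)|\ge2^\ell$, and let $K_\ell$ be the subcomplex generated by these simplices. Let $\cT_\ell$ be the union of the $2^\ell$ edges of $\cT$ joining depth $\ell-1$ to depth $\ell$. Set
\[
K^+=(\{\text{root}\}\times K)\cup\bigcup_{\ell\ge1}\cT_\ell\times K_\ell,
\]
triangulated by coning with $K$ kept. Since the $K_\ell$ decrease, $K^+$ deformation retracts to $K$. It has bounded type, and the number of new cells is at most
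\[
C\sum_{\ell\ge1}2^\ell\,\#\{\sigma:|a(\sigma)|\ge2^\ell\}\le 2C\|a\|_1.
\]

Let $\mu_\ell$ be the average of the vertices of depth $\ell$. Let $\nu_\ell$ be the average of the edges of $\cT_\ell$, oriented away from the root. Their nonzero coefficients are $2^{-\ell}$, and $\partial\nu_\ell=\mu_\ell-\mu_{\ell-1}$. The chain
\[
\mu_0\times a+\partial\sum_{\ell\ge1}\nu_\ell\times a_\ell
=\sum_{\ell\ge0}\mu_\ell\times(a_\ell-a_{\ell+1})-\sum_{\ell\ge1}\nu_\ell\times\partial a_\ell
\]
has boundary $\partial a$. It is bounded because $\|a_\ell-a_{\ell+1}\|_\infty\le2^{\ell+1}$ and
\[
\|\partial a_\ell\|_\infty\le\|\partial a\|_\infty+\|\partial(a-a_\ell)\|_\infty\le L+L2^\ell.\qedhere
\]
\end{proof}

\section{Quantitative cones}\label{sec:cone}

\begin{proposition}\label{prop:cone}
Let $X$ be a complex of type $L$ and dimension at most $n$, with $V=\Delta(X)\ge2$. Suppose that at most $L$ real cycles $z$ on $X$ are given, each with $\|z\|_\infty\le L$. Then $X$ is a subcomplex of a contractible complex $K$ of bounded type such that $\Delta(K)\le CV(\log V)^n$, and each given cycle bounds a real chain $a$ in $K$ with $\|a\|_1\le CV(\log V)^n$.
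\end{proposition}

The proof occupies this section. We map the cone on $X$ to $\cT^{n+1}$. Where many sheets of the cone have the same image, we identify them. Elsewhere we keep the sheets separate and use larger cells.

\subsection{A random map to a product of trees}

Color each vertex of the barycentric subdivision of $X$ by the dimension of the corresponding simplex. Complete each maximal simplex to an $n$-simplex by adding new vertices of the missing colors. This gives a complex $Y$ of bounded type with $\Delta(Y)\le CV$. Call its $n$-simplices \emph{facets}. Each facet has one vertex of each color $0,\ldots,n$, and we orient it by this order. We view the given cycles as cycles on $Y$.

Let $N$ be the least integer with $2^N\ge\Delta(Y)$, and let $R=2^h$ be the least power of $2$ with $R\ge12N$. Put $S=2^NN^n$, so that $S\le CV(\log V)^n$.

Let $Q$ be the space of functions $t$ from the vertices of $Y$ to $[0,R]$ whose support is empty or spans a simplex. It is the union of the cubes $Q_\sigma=\{t:\operatorname{supp}t\subset\sigma\}$. For a facet $\sigma$, the colors identify $Q_\sigma$ with $[0,R]^{n+1}$. The space $Q$ is a cone with base $\partial_+Q=\{t:\max t=R\}$, and we identify this base with $Y$ by radial projection.

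For each vertex $x$ of $Y$, choose independently and uniformly a unit speed path $\gamma_x\colon[0,R]\to\cT$ descending from the root. Define $\phi\colon Q\to\cT^{n+1}$ on the cube of a facet $\sigma=[x_0,\ldots,x_n]$ by
\[
\phi(t_0,\ldots,t_n)=(\gamma_{x_0}(t_0),\ldots,\gamma_{x_n}(t_n)).
\]
These formulas agree on overlaps, and $\phi$ is injective on each $Q_\sigma$.

A vertex $v$ of $\cT^{n+1}$ has a vector of $n+1$ depths, whose sum we denote by $|v|$. At most $(s+1)^n$ depth vectors have sum $s$, and each belongs to $2^s$ vertices. Hence
\begin{equation}\label{eq:shallow}
\#\{v:|v|\le N\}\le CS.
\end{equation}
A facet $\sigma$ \emph{passes through} $v$ if $v\in\phi(Q_\sigma)$. This event has probability $2^{-|v|}$ if all depths of $v$ are at most $R$, and is impossible otherwise. For disjoint facets the events are independent.

Let $w(v)$ be the number of facets through $v$, and let $d(v)$ be the number of ordered pairs of disjoint facets through $v$. Each facet meets at most $D$ facets, where $D$ is bounded. So $d(v)\ge w(v)(w(v)-D)$, which gives
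\begin{equation}\label{eq:wd}
w(v)\le D+d(v).
\end{equation}
Call $v$ \emph{crowded} if $d(v)>0$ or $|v|=0$. Moving a coordinate of a crowded vertex toward the root keeps it crowded. For an $n$-cycle $z$, let $Z(v)$ be the sum of $z(\sigma)$ over the facets through $v$.

\begin{lemma}\label{lem:random}
The paths can be chosen so that all depths of each crowded vertex are less than $3N$, and so that for each given $n$-cycle,
\[
\sum_{|v|\ge N}d(v)\le CS,\qquad \sum_{|v|\le N+n+1}|Z(v)|\le CS.
\]
\end{lemma}

\begin{proof}
The probability that the paths of some two distinct vertices agree on $[0,3N]$ is at most $\frac12\cdot 4^N2^{-3N}\le\frac14$. If no two agree there, the condition on depths holds.

We have $\mathbb{E}\,d(v)\le4^{N-|v|}$. So the first sum has expectation at most
\[
\sum_{s\ge N}(s+1)^n\,2^s\,4^{N-s}\le CS.
\]
The coloring maps an $n$-cycle $z$ to an $n$-cycle on the $n$-simplex, which must be zero. Thus $\sum_\sigma z(\sigma)=0$, and $\mathbb{E}\,Z(v)=0$. Only pairs of intersecting facets contribute to the variance of $Z(v)$, and each pair contributes at most $C2^{-|v|}$. Hence $\mathbb{E}\,|Z(v)|\le C2^{(N-|v|)/2}$. So the second sum has expectation at most
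\[
C\sum_{s\le N+n+1}(s+1)^n\,2^{s}\,2^{(N-s)/2}\le CS.
\]
There are boundedly many sums to control, and Markov's inequality finishes the proof.
\end{proof}

Fix such a choice of paths.

\subsection{A graded tiling of the cone}

By a \emph{$2^k$-cube} we mean an $(n+1)$-dimensional cube of the standard grid of mesh $2^k$ in $Q_\sigma$, for some facet $\sigma$. Let $I_0$ be the union of the unit cubes whose lowest corner is sent by $\phi$ to a crowded vertex. For $1\le k\le h$, let $I_k$ be the union of the $2^k$-cubes whose lowest corner lies in $I_{k-1}$. Then $I_h=Q$.

Suppose that a cube in $Q_{\sigma'}$ meets $Q_\sigma$. The intersection contains its lowest corner, and lies in the cube of $Q_\sigma$ with the same size and the same lowest corner. So $I_k\cap Q_\sigma$ is the union of the selected cubes of $Q_\sigma$ itself. The following properties now follow by induction on $k$.

\begin{enumerate}[label=(\alph*)]
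\item\label{Ia} $I_k$ is closed under decreasing coordinates.
\item\label{Ib} $I_k$ is a neighborhood of $I_{k-1}$ in $Q$. Indeed, any $2^k$-cube containing a point of $I_{k-1}$ has its lowest corner in $I_{k-1}$.
\item\label{Ic} All coordinates of points of $I_k$ are at most $3N+2^{k+1}-2$. In particular, $I_{h-2}$ misses $\partial_+Q$.
\end{enumerate}

The \emph{inner tiles} are the unit cubes in $I_0$. The \emph{outer tiles of layer $k$}, for $1\le k\le h$, are the $2^{k-1}$-cubes contained in $I_k$ but not in $I_{k-1}$. The tiles cover $Q$ and have disjoint interiors. By \ref{Ib}, the sides of two tiles that meet differ by a factor of at most $2$. By \ref{Ic}, a tile meeting $\partial_+Q$ has side at least $R/4$.

To count the outer tiles, divide the $2^{k-1}$-cubes of $Q_\sigma$ into diagonals in the direction $\mathbf 1=(1,\ldots,1)$. There are at most $(n+1)(R/2^{k-1})^n$ diagonals. If $t\in I_k$ and $t-2^k\mathbf 1$ lies in $Q_\sigma$, then $t-2^k\mathbf 1\in I_{k-1}$ by \ref{Ia}. So each diagonal contains at most two tiles of layer $k$. Summing over $k$ and over the facets gives
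\begin{equation}\label{eq:outer}
\#\{\text{outer tiles}\}\le C2^NR^n\le CS.
\end{equation}

Two relatively open faces of dyadic cubes are disjoint or nested. If an open face of a tile properly contains an open face of a smaller tile, then it is a union of open faces of smaller tiles. To see this, pass to the dyadic parent of the smaller tile, which has the given face as a face and is a union of smaller tiles. Therefore the minimal open faces of tiles form a regular cell structure on $Q$. Each tile contains boundedly many cells, and so does each simplex of $Y=\partial_+Q$.

\subsection{Proof of Proposition~\ref{prop:cone}}

Let $K_0$ be the quotient of $Q$ in which two points of $I_0$ are identified when they have the same image under $\phi$. The map $\phi$ descends to $K_0$, so each $Q_\sigma$ embeds in $K_0$. The identifications match faces of unit cubes, so $K_0$ is a regular cell complex. It contains $Y=\partial_+Q$, by \ref{Ic}. The contraction $t\mapsto\theta t$, $0\le\theta\le1$, preserves $I_0$ and respects the identifications. Hence $K_0$ is contractible.

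\smallskip\noindent\emph{Local geometry.}
Let $y$ be a vertex of $K_0$. An inner tile of $K_0$ is determined by its image in $\cT^{n+1}$, so at most $3^{n+1}$ inner tiles contain $y$. Suppose that an outer tile of $Q_\sigma$ contains $y$. The image of its lowest corner is not crowded, so $\phi(y)$ is not crowded either. By \eqref{eq:wd}, at most $D$ facets pass through $\phi(y)$, and $\sigma$ is one of them. Each of these facets contributes at most $2^{n+1}$ tiles containing $y$. Thus $y$ lies in boundedly many cells.

\smallskip\noindent\emph{Size.}
By \eqref{eq:shallow} and Lemma~\ref{lem:random}, there are at most $CS$ crowded vertices. Each is the lowest corner of at most $2^{n+1}$ inner tiles of $K_0$. With \eqref{eq:outer}, this shows that $K_0$ has at most $CS$ cells.

\smallskip\noindent\emph{Fillings.}
A given $p$-cycle $z$ bounds the image $a$ in $K_0$ of its cone $\sum_\sigma z(\sigma)Q_\sigma$. If $p<n$, each $Q_\sigma$ in this sum has at most $R^{p+1}\le R^n$ cells of dimension $p+1$. So $\|a\|_1\le CS$.

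Now let $p=n$. The outer tiles have bounded coefficients in $a$, so they contribute at most $CS$ to $\|a\|_1$. An inner tile is determined by its highest corner $v\in\cT^{n+1}$, and its coefficient is $\pm Z(v)$. The inner tiles with $|v|\le N+n+1$ contribute at most $CS$, by Lemma~\ref{lem:random}. For any other inner tile, the lowest corner $v^-$ is crowded and $|v^-|>N$. So $d(v^-)\ge1$, and \eqref{eq:wd} gives
\[
|Z(v)|\le Cw(v^-)\le C(D+1)\,d(v^-).
\]
By Lemma~\ref{lem:random} again, these tiles contribute at most $CS$.

\smallskip
Finally, attach $X\times[0,1]$ to $K_0$ along $X\times1\subset Y$, and triangulate by coning with $X=X\times0$ kept. Extend each filling across this cylinder. The resulting complex $K$ has all the required properties. \qed

\section{Linear fillings of multiples of a cycle}\label{sec:stable}

For a cycle $z$ on $X$, write $z^{(r)}$ for the cycle on $rX$ which equals $z$ on each copy. The involutions in the next proof are those of Gaifullin~\cite{Gaifullin2}. We apply his construction to the cone on $z$, leave one facet unglued, and keep track of multiplicities.

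\begin{proposition}\label{prop:stable}
Let $X$ have type $L$, and let $z$ be an integral cycle on $X$ with $\|z\|_\infty\le L$. For some $r\ge1$, there is a complex $X^+\supset rX$ of bounded type with $\Delta(X^+)\le Cr\Delta(X)$, in which $z^{(r)}$ bounds a bounded real chain.
\end{proposition}

\begin{proof}
We may assume that $z\ne0$. Let $p=\dim z$ and $J=\{0,\ldots,p\}$. The barycentric subdivision $z'$ of $z$ is supported on simplices of $X'$ having one vertex of each color in $J$. Orient them by the order of the colors. Let $\Sigma$ be a set containing $|z'(\sigma)|$ copies of each such simplex $\sigma$, each carrying the sign of $z'(\sigma)$.

Let $\omega\subsetneq J$. Among the elements of $\Sigma$ with a prescribed face of colors $\omega$, half are positive and half are negative. For $|\omega|=p$ this is the equation $\partial z'=0$, and the other cases follow by summing. So some involution of $\Sigma$ reverses signs and preserves the face of colors $\omega$.

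\smallskip\noindent\emph{Commuting involutions.}
Let $\cW$ be the family of nonempty subsets of $J\sqcup\{*\}$ which do not contain $J$. For $\omega\in\cW$, choose a sign-reversing involution $\lambda_\omega$ of $\Sigma$ preserving the face of colors $\omega\cap J$. Let $H_\omega$ be the group generated by the $\lambda_{\omega'}$ with $\omega\subset\omega'\in\cW$. Let $\cL_\omega$ be the conjugacy class of $\lambda_\omega$ in $H_\omega$. Its elements are again sign-reversing involutions preserving the face of colors $\omega\cap J$. If $\gamma\subset\omega$, then $\cL_\omega\subset H_\gamma$, so conjugation by an element of $\cL_\omega$ preserves $\cL_\gamma$.

If $\omega\ne\{*\}$, then $H_\omega$ preserves a nonempty face, so its orbits have bounded size. It also has boundedly many generators. Its orbits therefore fall into boundedly many isomorphism types, and $H_\omega$ has bounded order. Put
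\[
r=|\cL_{\{*\}}|,\qquad m=\prod_{\omega\ne\{*\}}|\cL_\omega|,\qquad E=\Sigma\times\prod_{\omega\in\cW}\cL_\omega.
\]
Then $m$ is bounded, and $|E|\le Cr\Delta(X)$. For $y=(s,(\Lambda_\gamma))\in E$, let $\epsilon(y)$ be the sign of $s$. For $\omega\in\cW$ define
\[
\Phi_\omega(y)=(\Lambda_\omega s,(\Lambda'_\gamma)),\qquad
\Lambda'_\gamma=\begin{cases}\Lambda_\omega\Lambda_\gamma\Lambda_\omega&\text{if }\gamma\subset\omega,\\ \Lambda_\gamma&\text{otherwise.}\end{cases}
\]
Each $\Phi_\omega$ is an involution reversing $\epsilon$. If $\gamma\subsetneq\omega$, then $\Phi_\gamma$ and $\Phi_\omega$ commute. Indeed, both composites send $s$ to $\Lambda_\omega\Lambda_\gamma s$. Both conjugate $\Lambda_\delta$ by $\Lambda_\omega\Lambda_\gamma$ if $\delta\subset\gamma$, and by $\Lambda_\omega$ for the other $\delta\subset\omega$. Both fix the remaining coordinates.

\smallskip\noindent\emph{Gluing permutohedra.}
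Let $\Pi$ be the $(p+1)$-dimensional permutohedron, barycentrically subdivided. Its facets $F_\omega$ are indexed by the nonempty proper subsets of $J\sqcup\{*\}$, that is, by $\cW\cup\{J\}$. A collection of facets has a common point exactly when the indices are nested. Define
\[
Z=(E\times\Pi)/{\sim},\qquad (y,x)\sim(\Phi_\omega y,x)\quad\text{for }\omega\in\cW,\ x\in F_\omega.
\]
The involutions acting at any one point commute, so each equivalence class has at most $2^{p+1}$ elements. Thus $Z$ is a complex of bounded type with $\Delta(Z)\le Cr\Delta(X)$. Since the gluings reverse signs, the bounded chain $\zeta=\sum_y\epsilon(y)\,y\times\Pi$ satisfies
\[
\partial\zeta=\sum_y\epsilon(y)\,y\times F_J.
\]
Let $Z_0\subset Z$ be the image of $E\times F_J$.

The faces of $F_J$ correspond to chains $\emptyset\ne\omega_1\subsetneq\cdots\subsetneq\omega_k=J$. Send the barycenter of such a face to the vertex $\max\omega_1$ of the simplex $\Delta^J$. This defines a simplicial map $g\colon F_J\to\Delta^J$ which takes $F_J\cap F_\omega$ into the face $\Delta^\omega$. Exactly one top-dimensional simplex maps onto $\Delta^J$, namely the one obtained from the chain $(J)$ by successively inserting $\{0,\ldots,p-1\},\ldots,\{0\}$. So $g$ has degree $\pm1$.

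Index $r$ copies of $X'$ by $\cL_{\{*\}}$. For $y=(s,(\Lambda_\gamma))$, map $y\times F_J$ by $g$ to the simplex $s$ in the copy indexed by $\Lambda_{\{*\}}$. The only gluings that meet $F_J$ have $\omega\subsetneq J$. They preserve both $\Lambda_{\{*\}}$ and the face of $s$ of colors $\omega$. So we obtain a well-defined simplicial map $Z_0\to rX'$. Compose it with a simplicial approximation $rX'\to rX$ of the identity.

Each pair $(s,\Lambda_{\{*\}})$ comes from exactly $m$ elements of $E$. Hence the composite is tame, and it sends $\partial\zeta$ to $\pm m\,z^{(r)}$. Let $X^+$ be the union of $Z$ and the simplicial mapping cylinder of this composite. Adding the prism on $\partial\zeta$ to $\zeta$ and dividing by $\pm m$ gives the required chain.
\end{proof}

\section{Quantitative PL and smooth null-bordism}\label{sec:proofs}

\subsection{Triangulated manifolds}

We first prove part (1) of Theorems~\ref{thm:polylog} and~\ref{thm:stable} in all four categories of Section~\ref{sec:criterion}. In particular, if $M$ carries a smoothing and is smoothly null-cobordant, the triangulated null-cobordisms will carry smoothings extending it.

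\begin{proof}[Proof of Theorem~\ref{thm:polylog}\,\textup{(1)}]
There are boundedly many characteristic cycles $z_F(M)$, and each is bounded. Apply Proposition~\ref{prop:cone} to $M$ and these cycles, and then apply Lemma~\ref{lem:spread} to each filling in turn. We obtain a contractible complex $K\supset M$ of bounded type, with $\Delta(K)\le C\Delta(M)(\log\Delta(M))^n$, in which every $z_F(M)$ bounds a bounded chain. Proposition~\ref{prop:criterion} gives $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}\,\textup{(1)}]
Clear the bounded denominators of each $z_F(M)$ and apply Proposition~\ref{prop:stable}. This gives integers $r_F$ and complexes $X_F^+\supset r_FM$. Let $r_0=\prod_Fr_F$, and let $X_1$ be the union of the complexes $(r_0/r_F)X_F^+$ along $r_0M$. In the unoriented cases take $r_0=1$ and $X_1=M$. Then $X_1$ has bounded type, $\Delta(X_1)\le Cr_0\Delta(M)$, and each $z_F(r_0M)$ bounds a bounded chain in $X_1$.

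By Proposition~\ref{prop:cone}, $X_1$ lies in a contractible complex $K_1$ of bounded type. The size of $K_1$ will not matter, because many copies of $X_1$ can share it. For $k\ge1$, let
\[
K=K_1\cup_{X_1\times0}\bigl(X_1\times[0,k]\bigr),
\]
triangulated by coning with $K_1$ and the integer levels kept. This complex is contractible and has bounded type. The levels $1,\ldots,k$ contain $kr_0M$, together with bounded fillings of its characteristic cycles. By Proposition~\ref{prop:criterion}, $kr_0M$ has a null-cobordism of bounded type with at most $C(\Delta(K_1)+kr_0\Delta(M))$ simplices.

Given $r$, write $r=kr_0+r'$ with $0\le r'<r_0$, and fill the remaining $r'$ copies by Theorem~\ref{thm:polylog}\,(1). The total number of simplices is at most $Cr\Delta(M)+C_M$, where $C_M$ is independent of $r$. For large $r$ this is at most $2Cr\Delta(M)$.
\end{proof}

\subsection{Smooth manifolds}

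We pass between metrics and triangulations by the two results used for this purpose in \cite[Section~5]{CL}.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} A closed smooth $n$-manifold $M$ has a piecewise smooth triangulation of type $C(n)$ with at most $C(n)V(M)$ simplices \cite[Theorem~3]{BDG}.
\item\label{S2} If $W$ is a compact triangulated PL $(n+1)$-manifold of type $L$, then every smoothing of $W$ satisfies $V(W)\le C(n,L)\Delta(W)$. This is \cite[Theorem~A.2]{MW}, in the form for manifolds with boundary given in \cite[Section~5]{CL}.
\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{thm:polylog}\,\textup{(2)} and~\ref{thm:stable}\,\textup{(2)}]
Triangulate $M$ by \ref{S1}. Apply the previous subsection with $B=BO$ or $BSO$, and then apply \ref{S2} to the resulting null-cobordism. Since $L=C(n)$, all constants depend only on $n$.
\end{proof}

\subsection{Manifolds over $\cA(G)$}

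\begin{proof}[Proof of Theorem~\ref{thm:groups}]
In the smooth case, first triangulate $M$ by \ref{S1}. We use the following result of Cha and Lim \cite[Theorem~A, Remark~1.5 and Section~5]{CL}. There is a triangulated bordism $W_0$ over $\cA(G)$ from $M$ to a trivial end $M_0$, which has bounded type and satisfies $\Delta(W_0)\le C\Delta(M)$. It is oriented if $M$ is oriented, and it is a smooth bordism if $M$ is smooth. The constants are independent of $G$ and of the map.

The manifold $M_0$ is null-cobordant, has bounded type, and has at most $C\Delta(M)$ simplices. Fill $M_0$, or $rM_0$, by the triangulated versions of Theorems~\ref{thm:polylog} and~\ref{thm:stable}. Map the filling to $B\cA(G)$ by a constant map, and glue it to $W_0$, or to $rW_0$. In the smooth case, finish with \ref{S2}.
\end{proof}

\section{Acyclic groups without linear bordism}\label{sec:acyclic}

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
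Let $H=\Z^n$, and let $A$ be an acyclic group containing $H$, for instance $\cA(H)$. Define $i_0,i_1\colon H\to H\times A$ by $i_0(h)=(h,1)$ and $i_1(h)=(h,h)$. The projection $H\times A\to H$ is a homology isomorphism and is left inverse to both maps. So $i_0$ and $i_1$ are homology isomorphisms. The subgroup $i_0(H)$ is normal and meets $i_1(H)$ trivially, so
\begin{equation}\label{eq:acylindrical}
\text{each conjugate of $i_0(H)$ meets each conjugate of $i_1(H)$ trivially.}
\end{equation}

\smallskip\noindent\emph{The groups.}
Let $\Gamma_k$ be the fundamental group of the following graph of groups on a path with vertices $0,\ldots,k+1$. The vertex groups are
\[
G_0=H,\qquad G_1=\cdots=G_k=H\times A,\qquad G_{k+1}=A.
\]
All edge groups are $H$. For $1\le j\le k$, the edge on the left of $j$ maps to $G_j$ by $i_0$, and the edge on the right maps by $i_1$. At the two ends we use the identity of $H$ and the inclusion in $A$.

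Start with $A$ and add the vertices $k,k-1,\ldots,0$ one at a time. By the Mayer--Vietoris sequence the homology never changes, so $\Gamma_k$ is acyclic. The free product $\Gamma$ of all the $\Gamma_k$ is also acyclic. Let $\phi_k$ be induced by $\pi_1(T^n)=G_0\subset\Gamma_k\subset\Gamma$. Since $\Gamma$ retracts onto $\Gamma_k$, it suffices to consider bordisms over $\Gamma_k$.

Let $T$ be the Bass--Serre tree of $\Gamma_k$, with vertices labelled $0,\ldots,k+1$, and let $o$ be the vertex of label $0$ with stabilizer $G_0$. The \emph{hull} of a tuple $(g_0,\ldots,g_p)$ in $\Gamma_k$ is the subtree spanned by the $g_io$. A \emph{branch vertex} of the hull is a vertex of valence at least $3$ in it.

We use homogeneous cochains with coefficients in $\Z/2$. Choose an $H$-invariant $n$-cocycle $\theta$ on $H$ which vanishes on constant tuples and satisfies $\theta[T^n]=1$. We claim that for each $1\le j\le k$ there is a $\Gamma_k$-invariant $n$-cochain $\psi$ on $\Gamma_k$ such that:
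\begin{enumerate}[label=(\roman*)]
\item\label{psi1} $\psi=\theta$ on tuples in $G_0=H$;
\item\label{psi2} $\delta\psi$ vanishes on each tuple whose hull has no branch vertex of label $j$.
\end{enumerate}

\smallskip\noindent\emph{Construction of $\psi$.}
Let $U$ be the component of $o$ in the subforest spanned by the vertices of label at most $j$. Its stabilizer $\Gamma'$ is the fundamental group of the graph of groups on $[0,j]$. The projections of the vertex groups to $H$ define a homomorphism $\Gamma'\to H$, through which $\Gamma'$ acts on $H$. Choose a $\Gamma'$-equivariant map $\pi\colon\Gamma_k\to H$ with $\pi(1)=1$. Then $\pi^*\theta$ is a $\Gamma'$-invariant cocycle on $\Gamma_k$.

Let $v$ be a vertex of $U$ with label $j$. An edge at $v$ is \emph{left} if it leads to label $j-1$, and \emph{right} otherwise. By \eqref{eq:acylindrical}, $\Gamma'$ acts freely on the pairs $(e,e')$ consisting of a left and a right edge at a common such vertex. So we can choose elements $b(e,e')\in H$ equivariantly.

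The \emph{direction} of $g\in\Gamma_k$ at $v$ is the first edge on the path from $v$ to $go$. Define $\chi_v(g_0,\ldots,g_n)$ as follows.
\begin{itemize}
\item If all the directions at $v$ are left, it equals $\theta(\pi g_0,\ldots,\pi g_n)$.
\item If the directions that occur are exactly one left edge $e$ and one right edge $e'$, use the same expression, with $\pi g_i$ replaced by $b(e,e')$ whenever $g_i$ has direction $e'$.
\item In all other cases it is $0$.
\end{itemize}
On the set of elements whose directions lie in a fixed pair of edges, $\chi_v$ is either zero or the pullback of $\theta$ along a map to $H$. Here we use that $\theta$ vanishes on constant tuples. Hence $\delta\chi_v$ vanishes on a tuple unless $v$ is a branch vertex of its hull. Put
\[
\psi_U=\pi^*\theta+\sum_v(\chi_v-\pi^*\theta),
\]
where $v$ runs over the vertices of $U$ with label $j$. On a given tuple, the term for $v$ vanishes unless some direction at $v$ is right. In that case $v$ lies on the path from $o$ to some $g_io$, so the sum is finite. The cochain $\psi_U$ is $\Gamma'$-invariant, and $\delta\psi_U=\sum_v\delta\chi_v$.

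Suppose that the hull of a tuple misses $U$. Then it lies beyond a single right edge at some vertex $v_0$. We have $\chi_{v_0}=0$ on this tuple, and the terms for $v\neq v_0$ vanish, so $\psi_U=0$ on it. The translates of $U$ are disjoint, and a hull meets only finitely many of them. Therefore
\[
\psi=\sum_{g\in\Gamma_k/\Gamma'}g\psi_U
\]
is a well-defined invariant cochain satisfying \ref{psi2}. A tuple in $G_0$ has hull $\{o\}$. For such a tuple only $\psi_U$ contributes, and all directions are left. This gives \ref{psi1}, and proves the claim.

\smallskip\noindent\emph{Counting simplices.}
Let $W$ be a triangulated bordism over $\Gamma_k$ from $(T^n,\phi_k)$ to a trivial end. Order its vertices. Label the vertices of the associated principal $\Gamma_k$-cover equivariantly by elements of $\Gamma_k$. Do this using the reduction of the cover to $G_0$ over $T^n$, and its trivialization over the other end.

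Each simplex of $W$ now determines a tuple up to translation. The simplices of $T^n$ give tuples in $G_0$ that represent $[T^n]$. Those of the trivial end give constant tuples, on which $\psi$ vanishes by invariance and \ref{psi1}. Thus
\[
\delta\psi([W])=\psi([\partial W])=\theta[T^n]=1.
\]
By \ref{psi2}, for each $j=1,\ldots,k$ some $(n+1)$-simplex of $W$ has a hull with a branch vertex of label $j$. A tree spanned by $n+2$ points has at most $n$ branch vertices. So $W$ has at least $k/n$ simplices of dimension $n+1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} B.~Barrett and D.~Hume, \emph{Thick embeddings of graphs into symmetric spaces via coarse geometry}, preprint (2021).

\bibitem{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{Bentley} J.~L. Bentley, \emph{Multidimensional divide-and-conquer}, Comm. ACM \textbf{23} (1980), 214--229.

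\bibitem{Berdnikov} A.~Berdnikov, \emph{Parsimonious cones}, arXiv:2211.14675.

\bibitem{BDG} J.-D. Boissonnat, R.~Dyer and A.~Ghosh, \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. \textbf{18} (2018), 399--431.

\bibitem{BBFIPP} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini and M.~B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. \textbf{6} (2014), 1--25.

\bibitem{CL} J.~C. Cha and G.~Lim, \emph{Quantitative bordism over acyclic groups and Cheeger--Gromov $\rho$-invariants}, arXiv:2404.11885.

\bibitem{CDMW} G.~R. Chambers, D.~Dotterrer, F.~Manin and S.~Weinberger, \emph{Quantitative null-cobordism}, with an appendix by Manin and Weinberger, J. Amer. Math. Soc. \textbf{31} (2018), 1165--1203.

\bibitem{CT} F.~Costantino and D.~Thurston, \emph{3-manifolds efficiently bound 4-manifolds}, J. Topol. \textbf{1} (2008), 703--745.

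\bibitem{Gaifullin1} A.~A. Gaifullin, \emph{Local formulae for combinatorial Pontrjagin classes}, arXiv:math/0407035.

\bibitem{Gaifullin2} A.~A. Gaifullin, \emph{Realisation of cycles by aspherical manifolds}, arXiv:0806.3580; see also \emph{Combinatorial realisation of cycles and small covers}, arXiv:1204.0208.

\bibitem{Gromov} M.~Gromov, \emph{Quantitative homotopy theory}, Prospects in Mathematics (Princeton, 1996), Amer. Math. Soc., 1999, 45--49.

\bibitem{HM} M.~W. Hirsch and B.~Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann. of Math. Studies 80, Princeton Univ. Press, 1974.

\bibitem{KM} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres.~I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem{LR} N.~Levitt and C.~Rourke, \emph{The existence of combinatorial formulae for characteristic classes}, Trans. Amer. Math. Soc. \textbf{239} (1978), 391--397.

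\bibitem{Lim} G.~Lim, \emph{Quantitative asphericalization and Gromov's linear bordism problem}, arXiv:2609.25116.

\bibitem{LW} G.~Lim and S.~Weinberger, \emph{Bounds on Cheeger--Gromov invariants and simplicial complexity of triangulated manifolds}, arXiv:2301.08870.

\bibitem{MW} F.~Manin and S.~Weinberger, \emph{Quantitative PL bordism}, arXiv:2311.16389.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Thom} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

\bibitem{Williamson} R.~E. Williamson, \emph{Cobordism of combinatorial manifolds}, Ann. of Math. \textbf{83} (1966), 1--33.

\bibitem{Zeeman} E.~C. Zeeman, \emph{Relative simplicial approximation}, Proc. Cambridge Philos. Soc. \textbf{60} (1964), 39--43.

\end{thebibliography}

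\end{document}
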